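\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\arank}{arank}
\DeclareMathOperator{\prank}{prank}
\DeclareMathOperator{\grank}{grank}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\Fb{\overline{\F}}
\def\e{\epsilon}
\def\cJ{\mathcal{J}}
\def\fa{\mathfrak{a}}

\title{Single-exponential constant for the partition rank\\ vs the analytic rank of tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen and Ye recently proved that the partition rank of an order $d$ tensor over a finite field is at most $C_d$ times its analytic rank, for an unspecified constant $C_d$. We give a different proof, which shows that one can take $C_d=48d^34^d$. Diagonal tensors over $\F_2$ force $C_d\geq (2^{d-1}-1)\ln 2$, so the optimal constant is $2^{\Theta(d)}$. We do not determine the base of the exponential.

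For two closely related problems we do determine it. The geometric rank is at most $2^{d+2}$ times the analytic rank, which is best possible up to an absolute constant. A polynomial of degree $d<\mathrm{char}(\F_q)$ whose phase has $U^d$ norm $\e$ has strength $O(d^62^d\log_q(1/\e))$, which is best possible up to a factor $O(d^6)$.
\end{abstract}

\section{Introduction}

Throughout the paper, $\F$ is a finite field with $q$ elements, $\chi$ is a nontrivial additive character of $\F$, and $d\geq 2$.

\subsection{Gowers norms and strength of polynomials}

A polynomial over $\F$ can fail to be equidistributed because it is built from a few polynomials of lower degree. In high characteristic this is known to be the only reason. We are interested in how the quantitative form of this statement depends on the degree.

\begin{definition}
Let $P$ be a polynomial over $\F$ of degree at most $d$. Its \emph{strength} $\str(P)$ is the least $s$ such that $P=G_1H_1+\dots+G_sH_s+R$, where $\deg R<d$ and, for each $j$, the polynomials $G_j$ and $H_j$ are homogeneous of positive degrees adding up to $d$.
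\end{definition}

In particular, $P$ is a function of $2\str(P)+1$ polynomials of degree less than $d$. For a complex-valued function $f$ on a finite abelian group, put $\partial_hf(x)=f(x+h)\overline{f(x)}$. The Gowers norms are given by $\|f\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k}\partial_{h_1}\cdots\partial_{h_k}f(x)$, and they satisfy $|\E_xf(x)|\leq\|f\|_{U^k}$.

Green and Tao \cite{GT} showed that a polynomial $P$ of degree $d<\mathrm{char}(\F)$ with $\|\chi(P)\|_{U^d}\geq\e$ is a function of boundedly many polynomials of lower degree; see also \cite{KL,BhL}. Janzer \cite{Janzer} and Mili\'cevi\'c \cite{Mil} obtained bounds that are polynomial in $\log(1/\e)$. The theorem of Chen and Ye \cite{CY26}, discussed below, gives $\str(P)=O_d(\log_q(1/\e))$. We determine the implied constant up to a factor polynomial in $d$.

\begin{theorem}\label{thm:poly}
Let $P:\F^n\to\F$ be a polynomial of degree $d<\mathrm{char}(\F)$ with $\|\chi(P)\|_{U^d}\geq\e>0$. Then
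$$\str(P)\leq 100\,d^6\,2^d\log_q(1/\e).$$
In particular, this holds whenever $|\E_x\chi(P(x))|\geq\e$.
\end{theorem}

Under the Gowers norm hypothesis, the constant cannot be made smaller than $2^{d-1}$; see Remark \ref{rem:sharp}. The corresponding inverse theorem is as follows.

\begin{theorem}\label{thm:inverse}
Under the assumptions of Theorem \ref{thm:poly}, there is a polynomial $P'$ of degree at most $d-1$ with $|\E_x\chi(P(x)-P'(x))|\geq\e^{100d^62^d}$.
\end{theorem}

\begin{proof}
Write $P=\sum_{j\leq s}G_jH_j+R$ with $s=\str(P)$. For $\alpha,\beta\in\F^s$, the polynomial $P_{\alpha,\beta}=\sum_j(G_j-\alpha_j)(H_j-\beta_j)$ differs from $P$ by a polynomial of degree less than $d$. For each $x$ we have $\E_{\alpha,\beta}\chi(P_{\alpha,\beta}(x))=q^{-s}$. Hence $|\E_x\chi(P_{\alpha,\beta}(x))|\geq q^{-s}$ for some $\alpha,\beta$, and Theorem \ref{thm:poly} finishes the proof.
\end{proof}

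\subsection{Analytic, partition and geometric rank of tensors}

An \emph{order $d$ tensor} is a multilinear form $T:V_1\times\dots\times V_d\to\F$, where the $V_k$ are finite dimensional vector spaces. Let
$$Z(T)=\{(x_1,\dots,x_{d-1}):T(x_1,\dots,x_{d-1},\cdot)\equiv0\}.$$
The three ranks below are due to Gowers and Wolf \cite{GW}, to Naslund \cite{Naslund}, and to Kopparty, Moshkovitz and Zuiddam \cite{KMZ}, respectively.

\begin{definition}
The \emph{analytic rank} of $T$ is $\arank(T)=-\log_q\bias(T)$, where $\bias(T)=\E_x\chi(T(x))$ is the density of $Z(T)$ in $V_1\times\dots\times V_{d-1}$.

The \emph{partition rank} $\prank(T)$ is the least number of terms needed to write $T$ as a sum of products $f(x_k:k\in A)\,g(x_k:k\notin A)$, where $f,g$ are multilinear and $\emptyset\neq A\subsetneq[d]$ may vary from term to term.

The \emph{geometric rank} $\grank(T)$ is the codimension of the variety defined over $\Fb$ by the equations of $Z(T)$.
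\end{definition}

We have $\arank(T)\leq\prank(T)$ \cite{Lovett}. We also have $\grank(T)\leq\prank(T)$, because in any decomposition the common zeros of the factors not involving $x_d$ lie in $Z(T)$.

In the opposite direction, Janzer \cite{Janzer} proved that $\arank(T)\leq r$ and $r\geq1$ imply $\prank(T)\leq(cr\log q)^{4^{d^d}}$, where $c$ is an absolute constant. Mili\'cevi\'c \cite{Mil} independently found a similar bound. Linear bounds followed for $d=3$ \cite{AKZ,CM21}. Cohen and Moshkovitz \cite{CM23} obtained a linear bound, with constant essentially $2^{d-1}-1$, over fields that are large in terms of the analytic rank. Moshkovitz and Zhu \cite{MZ22} weakened the condition on the field, and deduced a bound that is linear up to a logarithmic factor over all finite fields.

Finally, Chen and Ye \cite{CY26} proved that $\prank(T)\leq C_d\arank(T)$ over every finite field. They do not compute or optimize $C_d$. As written, the elimination step of their proof alone loses a factor $2^{\Theta(d^2)}$. The dependence on the order has been studied from below by Lampert and Moshkovitz \cite{LM} and by Chen and Zhao \cite{CZ}.

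Our main result is that the constant is exponential in $d$.

\begin{theorem}\label{thm:main}
Every order $d$ tensor $T$ over a finite field satisfies
$$\prank(T)\leq 48\,d^3\,4^d\arank(T).$$
In terms of the size $q$ of the field, we also have
$$\prank(T)\leq 17\,d^4\,2^d\Big(\frac q{q-1}\Big)^{d-1}\arank(T).$$
If $0<\e\leq1$ and $q\geq 2^{12d^2}\e^{-2d}$, then $\prank(T)\leq(1+\e)(2^{d-1}-1)\arank(T)$.
\end{theorem}

The last assertion gives the constant of \cite{CM23,MZ22} under a condition on $q$ that does not involve $T$. Our proof does not use the theorem of Chen and Ye, so it also gives a new proof of that theorem.

We pass from small fields to large ones through the geometric rank. It is equivalent to the analytic rank by \cite{CY24,MZ24,BL}, and Moshkovitz and Zhu \cite{MZ24} obtain $\grank(T)\leq\exp(O(d\log\log d))\arank(T)$. We prove an essentially optimal version. Put
$$\kappa(q,d)=-\log_q\big(1-(1-1/q)^{d-1}\big).$$

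\begin{theorem}\label{thm:geom}
Every order $d$ tensor $T$ over $\F$ satisfies
$$\grank(T)\leq\min\Big\{\frac{d-1}{\kappa(q,d)},\,2^{d+2}\Big\}\arank(T).$$
\end{theorem}

For strength in high characteristic, no exponential factor is needed at all.

\begin{theorem}\label{thm:strength}
Suppose that $d<\mathrm{char}(\F)$. Let $T$ be an order $d$ tensor with $V_1=\dots=V_d$, and let $P_T(v)=T(v,\dots,v)$. Then $\str(P_T)\leq100\,d^6\arank(T)$.
\end{theorem}

Theorem \ref{thm:poly} follows from this by the usual polarization argument. The $d$-fold additive derivative of $P$ in directions $h_1,\dots,h_d$ is a tensor $T(h_1,\dots,h_d)$. The degree $d$ part of $P$ is $P_T/d!$, and $\bias(T)=\|\chi(P)\|_{U^d}^{2^d}$. So $\str(P)=\str(P_T)$ and $\arank(T)\leq2^d\log_q(1/\e)$.

\begin{remark}\label{rem:sharp}
The diagonal tensor $\sum_{j\leq n}x_{1,j}\cdots x_{d,j}$ has geometric rank $n$, partition rank $n$ and analytic rank $\kappa(q,d)n$. So the first bound in Theorem \ref{thm:geom} is within a factor $d-1$ of the truth for every $q$. Moreover $1/\kappa(2,d)\geq(2^{d-1}-1)\ln2$. Hence the bound $2^{d+2}$ is optimal up to an absolute constant, and the optimal $C_d$ satisfies
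$$(2^{d-1}-1)\ln 2\leq C_d\leq48d^34^d.$$

Now let $d<\mathrm{char}(\F)$ and $P=\sum_{j\leq n}x_j^d$. In a decomposition $P=\sum_jG_jH_j$, all partial derivatives of $P$ vanish at the common zeros over $\Fb$ of the $G_j$ and $H_j$. So $\str(P)\geq n/2$. The norm $\e=\|\chi(P)\|_{U^d}$ satisfies $2^d\log_q(1/\e)=\kappa(q,d)n\leq n$, and therefore $\str(P)\geq2^{d-1}\log_q(1/\e)$.
\end{remark}

The statement one would most like is $C_d=2^{d+o(d)}$, and we have not been able to prove or disprove it. Our argument loses a factor of about $2^d$ twice: once between the analytic and geometric ranks, and once between the geometric and partition ranks. The first loss is unavoidable. The second may not be, but even over algebraically closed fields the best constant in $\prank\leq C\grank$ is, as far as we know, only known to lie between $d/2-o(d)$ \cite{CZ} and $2^{d-1}-1$ \cite{CM23}.

\section{The proof of Theorem \ref{thm:main}}

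\subsection{Notation and preliminaries}

From now on $m=d-1$, and we regard a tensor as a multilinear map $T:V_1\times\dots\times V_m\to W$ with $W=V_d^*$. Then $Z(T)$ is the zero set of $T$. We write $V=V_1\oplus\dots\oplus V_m$, $n_k=\dim V_k$ and $N=\dim V$. If $\K$ is an extension of $\F$, then $T^{\K}$ is the same tensor considered over $\K$. Clearly $\grank(T^{\K})=\grank(T)$.

We need three known facts, and include their short proofs.

\begin{lemma}\label{lem:coset}
Let $U_k\subset V_k$ be subspaces and let $a_k\in V_k$. Then $T$ has at least as many zeros in $\prod_kU_k$ as in $\prod_k(a_k+U_k)$. Consequently, restricting $T$ to $\prod_kU_k$ does not increase its analytic rank.
\end{lemma}

\begin{proof}
When the other variables are fixed, the zeros of $T$ in $V_k$ form a subspace. This subspace meets $U_k$ in at least as many points as it meets $a_k+U_k$. So we may replace the cosets by the subspaces one at a time. The second assertion follows by averaging over the $a_k$.
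\end{proof}

\begin{lemma}[Baily and Lampert \cite{BL}]\label{lem:BL}
We have $\arank(T)\leq m\grank(T)$.
\end{lemma}

\begin{proof}
Let $z_n$ be the number of $x\in V[t]$ of degree less than $n$ with $T(x)=0$. The constant term of such an $x$ lies in $Z(T)$. By Lemma \ref{lem:coset}, each constant term occurs at most as often as $0$ does, that is, at most $z_{n-1}$ times. So $z_n\leq|Z(T)|^n$.

Let $\K=\F[t]/(f)$, where $f$ is irreducible of degree $l$, and let $n=\lceil l/m\rceil$. If $\deg x<n$, then $\deg T(x)<l$, so $T(x)$ vanishes modulo $f$ only if it vanishes. Applying Lemma \ref{lem:coset} to $T^{\K}$, viewed as an $\F$-multilinear map, gives
$$\bias(T^{\K})\leq z_nq^{-nN}\leq\bias(T)^n.$$
By the Lang--Weil estimate \cite{LW}, applied to a component of largest dimension, $\bias(T^{\K})\geq\frac12q^{-l\grank(T)}$ for infinitely many $l$. Let $l$ tend to infinity.
\end{proof}

\begin{lemma}\label{lem:extension}
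If $[\K:\F]=l$, then the partition rank of a tensor, or the strength of a polynomial, over $\F$ is at most $l$ times its value over $\K$.
\end{lemma}

\begin{proof}
In a decomposition over $\K$, expand the first factor of each term in an $\F$-basis of $\K$. Then apply to all coefficients an $\F$-linear map $\K\to\F$ that fixes $1$.
\end{proof}

\subsection{The two main lemmas and their consequences}

For $a\in V$, let $M_k(a):V_k\to W$ be the linear map $x\mapsto T(a_1,\dots,a_{k-1},x,a_{k+1},\dots,a_m)$. It does not depend on $a_k$. Put
$$r_k(a)=\rank M_k(a),\qquad\rho(a)=\sum_{k\leq m}r_k(a).$$
For $a\in Z(T)$, define polynomial maps $\Phi_k:V\to W$ by
$$\Phi_k(x)=T(a_1+x_1,\dots,a_{k-1}+x_{k-1},\,x_k,\,a_{k+1},\dots,a_m).$$
The linear part of $\Phi_k$ is $M_k(a)x_k$, and telescoping gives
\begin{equation}\label{eq:telescope}
T(a+x)=\Phi_1(x)+\dots+\Phi_m(x).
\end{equation}

A \emph{jet} in a vector space $U$ is an element $u_1t+\dots+u_mt^m$ of $U[t]/(t^{m+1})$. Let $\cJ(a)$ be the set of jets $x$ in $V$ with $\Phi_k(x)\equiv0\pmod{t^{m+1}}$ for all $k$. Define the \emph{defect} $e(a)$ by
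$$|\cJ(a)|=q^{m(N-\rho(a))-e(a)}.$$
If the equations $\Phi_k=0$ define a smooth scheme at the origin, then the defect is zero. Our first main lemma says that over a large field there are points at which the defect is small.

\begin{lemma}\label{lem:large}
Let $0<\gamma\leq1$, let $q\geq(42m^6/\gamma^2)^m$ and let $r=\arank(T)$. Then there is a random point $a\in Z(T)$ such that $\E\,r_k(a)\leq(1+\gamma)r$ for every $k$, and $\E\,e(a)\leq\gamma r$.
\end{lemma}

The second main lemma holds over every finite field. For $y\geq0$, put
$$\psi(y)=-\ln\Big(\frac1q+\Big(1-\frac1q\Big)\exp(-y)\Big).$$

\begin{lemma}\label{lem:small}
Let $w_1,\dots,w_m\geq1$ be powers of the characteristic of $\F$, and let $\sigma=\sum_k1/w_k$. Define $y_m=(\ln q)/w_m$, and $y_k=\psi(w_ky_{k+1})/w_k$ for $k<m$. Then
$$\bias(T)\leq\exp\big(-y_1\grank(T)/\sigma\big).$$
\end{lemma}

In the rest of this subsection we deduce the theorems from these two lemmas. The first step turns a point of small defect into a partial decomposition. The \emph{polarization} of a homogeneous polynomial map $S:V\to W$ of degree $m$ is
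$$\widetilde S(h_1,\dots,h_m)=\sum_{A\subset[m]}(-1)^{m-|A|}S\Big(\sum_{i\in A}h_i\Big).$$
In every characteristic, this is a multilinear map $V^m\to W$ with $\widetilde S(x,\dots,x)=m!\,S(x)$.

\begin{lemma}\label{lem:taylor}
Let $a\in Z(T)$. There are polynomials $G_{k,j}$ and $W$-valued formal power series $H_{k,j}$ on $V$, for $k\leq m$ and $j\leq r_k(a)$, and a homogeneous polynomial map $S:V\to W$ of degree $m$, with the following properties.
\begin{enumerate}
\item Each $G_{k,j}$ is the composition of $\Phi_k$ with a linear functional on $W$.
\item $T-S$ is the degree $m$ part of $\sum_{k,j}G_{k,j}H_{k,j}$.
\item $\arank(\widetilde S)\leq2^me(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $k$, choose $r_k(a)$ functionals on $W$ whose compositions with $M_k(a)$ are linearly independent. Let $G_{k,j}$ be their compositions with $\Phi_k$. These $\rho(a)$ polynomials vanish at $0$ and have independent linear parts. Let $L$ be the common kernel of the linear parts, and let $\pi:V\to L$ be a linear projection. Then the $G_{k,j}$ and the coordinates of $\pi x$ form a system of formal coordinates at $0$. Hence
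\begin{equation}\label{eq:division}
T(a+x)=\sum_{k,j}G_{k,j}(x)H_{k,j}(x)+F(\pi x)
\end{equation}
for some $W$-valued power series $H_{k,j}$ on $V$ and $F$ on $L$. Let $F_m$ be the degree $m$ part of $F$, and put $S=F_m\circ\pi$. The degree $m$ part of $T(a+x)$ is $T(x)$, so the first two properties hold.

A formal change of coordinates acts bijectively on jets. All the $G_{k,j}$ vanish on $\cJ(a)$, so $\pi$ is injective on $\cJ(a)$. By (\ref{eq:telescope}) and (\ref{eq:division}), $F$ vanishes modulo $t^{m+1}$ on $\pi(\cJ(a))$. Since $\dim L=N-\rho(a)$, this set contains a proportion $q^{-e(a)}$ of the jets $z=z_1t+\dots+z_mt^m$ in $L$.

Let $\Psi(z)$ be the coefficient of $t^m$ in $F(z)$. It is $F_m(z_1)$ plus a polynomial of degree less than $m$ in $z_1,\dots,z_m$. Its $m$-fold additive derivative is therefore $\widetilde F_m$, evaluated at the $z_1$-components of the $m$ directions. With $\varphi$ uniform in $W^*$, Jensen's inequality gives
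$$q^{-e(a)}\leq\P_z(\Psi(z)=0)=\E_{\varphi}\E_z\chi(\varphi\Psi(z))\leq\E_\varphi\|\chi(\varphi\Psi)\|_{U^m}\leq\Big(\E_\varphi\E_{h\in L^m}\chi\big(\varphi\widetilde F_m(h)\big)\Big)^{1/2^m}.$$
The last expectation is $\bias(\widetilde F_m)$, which equals $\bias(\widetilde S)$ because $\pi$ is surjective.
\end{proof}

\begin{lemma}\label{lem:largefield}
Let $0<\e\leq1$ and $q\geq2^{12d^2}\e^{-2d}$. Then $\prank(T)\leq(1+\e)(2^m-1)\arank(T)$. If, in addition, $T$ is as in Theorem \ref{thm:strength}, then $\str(P_T)\leq(1+\e)m^2\arank(T)$.
\end{lemma}

\begin{proof}
Let $\gamma=2^{-m-2}\e$. Then $42m^6/\gamma^2=672m^64^m/\e^2\leq2^{12m}/\e^2$, so Lemma \ref{lem:large} applies. Note also that $(1+\gamma)/(1-2^m\gamma)\leq1+\e$.

There are finitely many tensors on the given spaces, and the nonzero ones have positive analytic rank. Let $C$ be the largest ratio $\prank/\arank$ among them. Suppose that $T$ attains it, and let $r=\arank(T)$.

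Take any $a\in Z(T)$ and apply Lemma \ref{lem:taylor}. Let $T'$ be the restriction of $\widetilde S$ to $V_1\times\dots\times V_m$. By Lemma \ref{lem:coset}, $\arank(T')\leq2^me(a)$. By inclusion--exclusion, $T'$ is the component of $S$ that has degree one in each of $x_1,\dots,x_m$. So $T-T'$ is the corresponding component of $\sum G_{k,j}H_{k,j}$.

Each $G_{k,j}$ is a sum of $2^{k-1}$ multilinear forms, one in the variables $(x_i:i\in A)$ for each $A$ with $k\in A\subset[k]$. The contribution of such a form to $T-T'$ is its product with a multilinear $W$-valued map in the remaining variables, which has partition rank at most one. Therefore
$$Cr=\prank(T)\leq\sum_k2^{k-1}r_k(a)+C\,2^me(a).$$
Averaging over the random point of Lemma \ref{lem:large} gives $C\leq(1+\gamma)(2^m-1)+2^m\gamma C$. This proves the first assertion.

For the second, let $C$ instead be the largest ratio $\str(P_T)/\arank(T)$ over nonzero tensors on the given spaces, and again suppose that $T$ attains it. Write $\iota v=(v,\dots,v)\in V$, and put
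$$T'(v_1,\dots,v_m)=\widetilde S(\iota v_1,\dots,\iota v_m)/m!.$$
Again $\arank(T')\leq2^me(a)$. Using superscripts for homogeneous parts, we have
$$P_T(v)-P_{T'}(v)=\sum_{k,j}\sum_{i=1}^mG_{k,j}^{(i)}(\iota v)\,\big\langle H_{k,j}^{(m-i)}(\iota v),v\big\rangle.$$
Both factors of each term have positive degree. So $\str(P_T)\leq m\rho(a)+C\,2^me(a)$, and averaging gives $C\leq(1+\gamma)m^2+2^m\gamma C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Apply Lemma \ref{lem:small} with all $w_k=1$. Since $1-\exp(-\psi(y))=(1-1/q)(1-\exp(-y))$, we get $1-\exp(-y_1)=(1-1/q)^m$. That is, $y_1=\kappa\ln q$, where $\kappa=\kappa(q,d)$. Hence $\grank(T)\leq(m/\kappa)\arank(T)$.

It remains to prove the bound $2^{d+2}=2^{m+3}$. We have
\begin{equation}\label{eq:kappa}
\kappa\geq\frac{(1-1/q)^m}{\ln q}\qquad\text{and}\qquad\kappa\geq1-\log_qm.
\end{equation}
If $q\geq m^2$, then $m/\kappa\leq2m\leq 2^{m+3}$. If $3\leq q<m^2$, then $m/\kappa\leq2m(3/2)^m\ln m\leq2^{m+3}$.

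For $q=2$ we apply Lemma \ref{lem:small} with $w_{m-j}=2^{\lfloor j/2\rfloor}$, so that $\sigma\leq4$. Here $\psi(y)=y/2-\ln\cosh(y/2)$ lies between $y/2-y^2/8$ and $y/2$. The upper bound gives $y_{m-j}\leq2^{-j}\ln2$. Consequently
$$\sum_{k<m}w_ky_{k+1}\leq\sum_{j\geq1}2^{\lfloor j/2\rfloor-j+1}\ln2=4\ln2.$$
The lower bound gives $y_k\geq\frac12y_{k+1}(1-w_ky_{k+1}/4)$, and so $y_1\geq(1-\ln2)2^{1-m}\ln2$. Since $1-\ln2>1/4$, we obtain $\arank(T)\geq2^{-m-3}\grank(T)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:strength}]
The last assertion of Theorem \ref{thm:main} is part of Lemma \ref{lem:largefield}. If $q\geq2^{12d^2}$, then all the other assertions follow from that lemma with $\e=1$.

Otherwise, let $\K$ be the extension of $\F$ of degree $l=\lceil12d^2/\log_2q\rceil$. Then $l\leq12d^2$ and $l\leq24d^2/\log_2q$. By Lemmas \ref{lem:extension}, \ref{lem:largefield} and \ref{lem:BL},
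$$\prank(T)\leq l\,2^d\arank(T^{\K})\leq l\,2^dd\grank(T).$$
The bound $2^{d+2}$ in Theorem \ref{thm:geom} now gives the first inequality of Theorem \ref{thm:main}. The other bound in Theorem \ref{thm:geom}, together with (\ref{eq:kappa}), gives
\begin{equation}\label{eq:lgrank}
l\grank(T)\leq(24\ln2)\,d^3\Big(\frac q{q-1}\Big)^{d-1}\arank(T).
\end{equation}
This yields the second inequality.

In the setting of Theorem \ref{thm:strength}, the same three lemmas give $\str(P_T)\leq2ld^3\grank(T)$. Here $q>d$, so $(q/(q-1))^{d-1}<3$. Since $144\ln2<100$, the theorem follows from (\ref{eq:lgrank}).
\end{proof}

\subsection{An overview of the proofs of the main lemmas}

The idea of obtaining a decomposition by expanding at a smooth point goes back to Schmidt \cite{Schmidt}; see also \cite{CM23,KLP}. The difficulty over a field of bounded size is that a suitable smooth point need not be rational. The strategy of removing only part of the tensor, so as to leave a remainder of smaller analytic rank, was proposed by Moshkovitz and Zhu \cite{MZ26} and carried out by Chen and Ye \cite{CY26}. The equations $\Phi_k=0$, and the weights $2^{k-1}$ attached to them, come from the walk on $Z(T)$ that defines local rank in \cite{MZ22}.

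What is new in Lemma \ref{lem:large} is the choice of the point. We take the distribution on $Z(T)$ that maximizes entropy plus a small multiple of $\E\rho$. Through the random point we draw a random polynomial curve of bounded degree inside $Z(T)$, one variable at a time. Moving along this curve costs very little entropy, so by maximality it cannot increase $\E\rho$ by much. Thus the ranks are nearly constant along the curves. This makes the curves numerous enough for their jets to force a small defect.

For Lemma \ref{lem:small}, we specialize the variables one at a time to random $\F$-points. For a diagonal tensor, each specialization keeps a binomially distributed number of the terms. We would like to show that this is the worst case. To do so we replace the geometric rank by a nilpotency index $\nu$, of the kind used to define $F$-pure thresholds \cite{TW,MTW}. Like the rank of a matrix, $\nu$ is detected by polynomials that vanish to high order wherever $\nu$ is small. B\'ezout's theorem with multiplicities then bounds all factorial moments of the drop in $\nu$ by those of a binomial distribution. The first moment bound is the multiplicity Schwartz--Zippel lemma of \cite{DKSS}.

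\subsection{Kernels of polynomial matrices}

Entropy, denoted by $H$, is measured in base $q$. Thus a uniformly random element of a vector space has entropy equal to the dimension. The first part of the next lemma is also used in \cite{MZ26,CY26}.

\begin{lemma}\label{lem:matrix}
Let $A(t)$ be a matrix over $\F[t]$ with $n$ columns, with entries of degree at most $\Delta$, and with rank $g$ over $\F(t)$.
\begin{enumerate}
\item If $\tau$ is uniform in $\F\setminus\{0\}$, then $\E\rank A(\tau)\geq(1-\Delta/(q-1))g$.
\item Let $\xi$ be uniformly distributed among the vectors in $\F[t]^n$ of degree less than $D$ with $A\xi=0$. Then for all $\tau\in\F$ and $1\leq l\leq D$,
$$H\big(\xi\bmod(t-\tau)^l\big)\geq l\big(n-(1+\Delta/D)g\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero $g\times g$ minor of $A$ has degree at most $g\Delta$, and it vanishes at $\tau$ to order at least $g-\rank A(\tau)$. Summing over $\tau$ proves the first part.

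Let $\Xi$ be the space in which $\xi$ is uniform. It is defined by $g$ of the rows of $A$, and each row imposes at most $D+\Delta$ linear conditions. So $\dim\Xi\geq nD-g(D+\Delta)$.

For $0\leq i<D$, let $L_i\subset\F^n$ consist of the values at $\tau$ of $\zeta/(t-\tau)^i$, where $\zeta$ ranges over the elements of $\Xi$ divisible by $(t-\tau)^i$. If $\zeta\in\Xi$ is divisible by $t-\tau$, then $\zeta/(t-\tau)\in\Xi$. Hence $L_0\supset L_1\supset\dots\supset L_{D-1}$. The image of $\Xi$ modulo $(t-\tau)^l$ has dimension $\sum_{i<l}\dim L_i$. Since the dimensions are nonincreasing and add up to $\dim\Xi$, this is at least $(l/D)\dim\Xi$.
\end{proof}

\subsection{The proof of Lemma \ref{lem:large}}

For $Y\in V$, write $Y_{-k}$ for the tuple obtained by omitting $Y_k$. If $Y$ is a random point of $Z(T)$, then $Y_k$ lies in the kernel of $M_k(Y)$, and this kernel is determined by $Y_{-k}$. Hence
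\begin{equation}\label{eq:fibre}
H(Y)\leq H(Y_{-k})+n_k-\E\,r_k(Y)\leq N-\E\,r_k(Y).
\end{equation}

\smallskip\noindent\emph{The random point.} Let $\lambda=\gamma/(2m)$. Among all random points of $Z(T)$, choose $a$ so as to maximize
$$H(a)+\lambda\,\E\rho(a).$$
The maximum exists by compactness. Comparison with the uniform distribution shows that it is at least $N-r$. By (\ref{eq:fibre}), $\E\,r_k(a)\leq r+\lambda\,\E\rho(a)$ for each $k$. Summing over $k$ and using $\lambda m\leq1/2$, we get
\begin{equation}\label{eq:rho}
\E\rho(a)\leq2mr.
\end{equation}
Therefore $\E\,r_k(a)\leq(1+\gamma)r$. It remains to bound the defect.

\smallskip\noindent\emph{The random curves.} Let $b=\lceil40m^5/\gamma^2\rceil+1$ and $\eta=1/(b-1)$. Put $D_k=mb^{k-1}$ and $\Delta_k=D_1+\dots+D_k=m(b^k-1)/(b-1)$. The hypothesis on $q$ gives $q\geq mb^m$, so
$$\Delta_{k-1}/D_k\leq\eta\qquad\text{and}\qquad\Delta_m/(q-1)\leq\eta.$$

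We choose $\xi_k\in V_k[t]$ successively for $k=1,\dots,m$. Write
$$c^k(t)=(a_1+t\xi_1,\dots,a_k+t\xi_k,a_{k+1},\dots,a_m),$$
so that $c^0(t)=a$. Given $a,\xi_1,\dots,\xi_{k-1}$, let $\xi_k$ be uniform among the vectors of degree less than $D_k$ with $M_k(c^{k-1}(t))\xi_k=0$. Then $\Phi_k(t\xi_1,\dots,t\xi_m)=0$ for all $k$. By induction, $T(c^k(t))=0$ identically in $t$.

The matrix $M_j(c^k(t))$ has entries of degree at most $\Delta_k$. Let $g_j^k$ be its rank over $\F(t)$. Setting $t=0$ shows that
\begin{equation}\label{eq:semicont}
g_j^k\geq r_j(a).
\end{equation}
Put
$$g_k=g_k^{k-1},\qquad\Gamma=\max_{0\leq k\leq m}\E\sum_jg_j^k.$$

\smallskip\noindent\emph{The ranks are nearly constant.} Let $\tau$ be uniform in $\F\setminus\{0\}$ and independent of everything else. Then $Y^k=c^k(\tau)$ is a random point of $Z(T)$, and $Y^0=a$. By the first part of Lemma \ref{lem:matrix},
\begin{equation}\label{eq:average}
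\E\,r_j(Y^k)\geq(1-\eta)\,\E g_j^k.
\end{equation}

We have $Y^k_{-k}=Y^{k-1}_{-k}$, and this tuple is determined by $a,\xi_1,\dots,\xi_{k-1},\tau$. Also $Y^k_k=a_k+\tau\xi_k(\tau)$. The second part of Lemma \ref{lem:matrix}, with $l=1$, gives
$$H(Y^k)\geq H(Y^{k-1}_{-k})+H(Y^k_k\mid a,\xi_1,\dots,\xi_{k-1},\tau)\geq H(Y^{k-1}_{-k})+n_k-(1+\eta)\,\E g_k.$$
On the other hand, (\ref{eq:fibre}) and (\ref{eq:average}) give
$$H(Y^{k-1})\leq H(Y^{k-1}_{-k})+n_k-(1-\eta)\,\E g_k.$$
So $H(Y^k)\geq H(Y^{k-1})-2\eta\Gamma$, and hence $H(Y^k)\geq H(a)-2m\eta\Gamma$ for all $k$.

By the maximality of $a$, it follows that $\E\rho(Y^k)\leq\E\rho(a)+2m\eta\Gamma/\lambda$. Take a $k$ at which the maximum defining $\Gamma$ is attained, and use (\ref{eq:average}). We obtain
$$(1-\beta)\Gamma\leq\E\rho(a),\qquad\text{where}\quad\beta=\eta\Big(1+\frac{2m}\lambda\Big)\leq\frac{5m^2\eta}\gamma\leq\frac\gamma{8m^3}.$$
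By (\ref{eq:rho}), $\Gamma\leq4mr$. By (\ref{eq:semicont}), for every $k$ we have
\begin{equation}\label{eq:gap}
\E\big(g_k-r_k(a)\big)\leq\E\sum_j\big(g_j^{k-1}-r_j(a)\big)\leq\Gamma-\E\rho(a)\leq\beta\Gamma.
\end{equation}

\smallskip\noindent\emph{Counting jets.} The reduction of $(t\xi_1,\dots,t\xi_m)$ modulo $t^{m+1}$ lies in $\cJ(a)$. We apply the chain rule, and then the second part of Lemma \ref{lem:matrix} at the point $0$ with $l=m$:
$$\E\log_q|\cJ(a)|\geq\sum_kH\big(\xi_k\bmod t^m\mid a,\xi_1,\dots,\xi_{k-1}\big)\geq m\sum_k\big(n_k-(1+\eta)\,\E g_k\big).$$
Together with (\ref{eq:gap}), this gives
$$\E\,e(a)\leq m\sum_k\big((1+\eta)\,\E g_k-\E\,r_k(a)\big)\leq m^2(\beta+\eta)\Gamma\leq8\beta m^3r\leq\gamma r.$$
This completes the proof of Lemma \ref{lem:large}. \qed

\subsection{The proof of Lemma \ref{lem:small}}

For a polynomial $P$ and a point $b$, let $\mult_bP$ be the least degree of a monomial of $P(b+h)$, viewed as a polynomial in $h$. We use the following standard form of B\'ezout's theorem \cite[Proposition 8.4 and Corollary 12.4]{Fulton}. If $n$ polynomials in $n$ variables over $\Fb$ have leading forms that vanish together only at the origin, then the sum over all points of the product of their multiplicities is at most the product of their degrees. The next lemma adds multiplicities to a familiar bound on the number of rational points of a variety; compare \cite[Section 4]{CM21}.

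\begin{lemma}\label{lem:bezout}
Let $P_1,\dots,P_l\in\Fb[x_1,\dots,x_n]$ be homogeneous of positive degree, and suppose that their common zero set has codimension $l$. Then
$$\E_{b\in\F^n}\prod_{i\leq l}\mult_bP_i\leq q^{-l}\prod_{i\leq l}\deg P_i.$$
\end{lemma}

\begin{proof}
Choose $n-l$ linear forms $\ell_j=\sum_i\alpha_{ji}x_i$ over $\Fb$ which, together with the $P_i$, vanish only at the origin. The polynomial $\sum_i\alpha_{ji}^q(x_i^q-x_i)$ has leading form $\ell_j^q$ and vanishes on $\F^n$. Apply B\'ezout's theorem to these $n-l$ polynomials and the $P_i$.
\end{proof}

Let $Q$ be a power of the characteristic, which will tend to infinity, and put $Q_k=w_kQ$. Let $\fa_k$ be the ideal generated by the $Q_k$th powers of the coordinates on $V_k$, over $\Fb$. It contains the $Q_k$th power of every linear form on $V_k$, so it does not depend on the choice of coordinates.

\begin{definition}
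Let $S$ be a multilinear map on $V_k\times\dots\times V_m$. Then $\nu(S)$ is the largest $s\geq0$ such that some product of $s$ coordinates of $S$, with repetitions allowed, lies outside $\fa_k+\dots+\fa_m$.
\end{definition}

We first compare $\nu$ with the geometric rank. When all $w_k=1$, this is a case of the known bound for the $F$-pure threshold in terms of the height and the degree of the generators \cite{TW}.

\begin{lemma}\label{lem:nulower}
We have $\nu(T)\geq Q\grank(T)/\sigma-O(1)$, where the implied constant does not depend on $Q$.
\end{lemma}

\begin{proof}
We may assume that $g=\grank(T)\geq1$. Put $u_k=\lceil g/(\sigma w_k)\rceil$. Then $u_k\leq g\leq n_k$ and $\sum_k(u_k-1)<g$. Choose generic subspaces $U_k\subset V_k\otimes\Fb$ of dimension $u_k$. The zeros of $T$ in the product of the projective spaces of the $V_k\otimes\Fb$ have codimension at least $g$. So $T$ has no zero in the product of the projective spaces of the $U_k$.

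Let $R_j$ be the space of forms on $\prod_kU_k$ that have degree $j$ in each factor. Let $E\subset R_1$ be spanned by the coordinates of $T$. The ring $\bigoplus_jR_j$ is the homogeneous coordinate ring of a Segre variety, on which $E$ has no common zero. By the Nullstellensatz, there is a $j_0$, independent of $Q$, with $R_j=E\cdot R_{j-1}$ for all $j>j_0$. Thus $R_{s+j_0}=E^s\cdot R_{j_0}$.

If $s+j_0\leq u_k(Q_k-1)$ for all $k$, then $R_{s+j_0}$ contains a monomial in which, for each $k$, the variables of $U_k$ have exponents less than $Q_k$. Hence $E^s$ is not contained in the restriction of $\fa_1+\dots+\fa_m$, and $\nu(T)\geq s$. Finally, $u_k(Q_k-1)\geq Qg/\sigma-g$.
\end{proof}

The next lemma is the specialization step. We write $S_b=S(b,\cdot,\dots,\cdot)$.

\begin{lemma}\label{lem:step}
Let $k<m$, let $S$ be a multilinear map on $V_k\times\dots\times V_m$, and let $y\geq0$. Then
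$$\E_{b\in V_k}\exp\big(-y\,\nu(S_b)/Q_k\big)\leq\exp\big(-\psi(y)\lfloor\nu(S)/Q_k\rfloor\big).$$
\end{lemma}

\begin{proof}
Put $s=\nu(S)$ and $n=\lfloor s/Q_k\rfloor$. We may assume that $n\geq1$. Let $B$ be the quotient of the ring of polynomials over $\Fb$ on $V_{k+1}\times\dots\times V_m$ by $\fa_{k+1}+\dots+\fa_m$. The coordinates of $S$ define linear maps $f_i:V_k\otimes\Fb\to B$. By definition, any product of more than $\nu(S_b)$ of the elements $f_i(b)$ is zero.

For $j\geq1$, let $J_j$ be the span of the polynomials
$$x\mapsto\varphi\big(f_{i_1}(x)\cdots f_{i_j}(x)\big),$$
where $\varphi$ is a linear functional on $B$. These polynomials are homogeneous of degree $j$. Expanding the product of the factors $f_i(b)+f_i(h)$ shows that
\begin{equation}\label{eq:mult}
\mult_bP\geq j-\nu(S_b)\qquad\text{for all }P\in J_j.
\end{equation}
Also, since $\nu(S)=s$, some $P^*\in J_s$ has a monomial with all exponents less than $Q_k$.

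\smallskip\noindent\emph{Claim.} If $1\leq j\leq s$ and $J_j$ vanishes on an irreducible variety $X$ of codimension $i$, then $s-j+1\leq i(Q_k-1)$.

\smallskip\noindent\emph{Proof of Claim.} Let $b$ be a smooth point of $X$ over $\Fb$. The completed local ring of the ambient space at $b$ is a power series ring $\mathcal O$ in variables $v_1,\dots,v_{n_k}$, where $I=(v_1,\dots,v_i)$ is the ideal of $X$. Let $\theta$ be the endomorphism of $\mathcal O$ that sets $v_1,\dots,v_i$ to zero, and extend it to $B\otimes\mathcal O$.

Since $J_j\subset I$, any product of $j$ of the elements $\theta(f_l)$ is zero. Each $f_l$ is the sum of $\theta(f_l)$ and an element of $B\otimes I$. So any product of $s$ of the $f_l$ lies in $B\otimes I^{s-j+1}$, and therefore $P^*\in I^{s-j+1}$.

Suppose that $s-j+1>i(Q_k-1)$. Then $P^*\in(v_1^{Q_k},\dots,v_i^{Q_k})$ by the pigeonhole principle. As $Q_k$ is a power of the characteristic, every monomial of $P^*(b+h)$ then has an exponent that is at least $Q_k$. But the degree $s$ part of $P^*(b+h)$ is $P^*(h)$. This contradiction proves the claim.

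\smallskip
By the claim, for $0\leq i<n$ the space $J_{(n-i)Q_k}$ does not vanish on any irreducible variety of codimension $i$. Since $\Fb$ is infinite, we can successively choose $P_i\in J_{(n-i)Q_k}$ so that $P_i$ does not vanish on any component of the zero set of $P_0,\dots,P_{i-1}$. Then the zero set of $P_0,\dots,P_{l-1}$ has codimension $l$ for every $l\leq n$.

Write $z_+=\max(z,0)$, and let $\mu=\mu(b)=(n-\nu(S_b)/Q_k)_+$. By (\ref{eq:mult}), $\mult_bP_i\geq Q_k(\mu-i)_+$. So Lemma \ref{lem:bezout} gives
\begin{equation}\label{eq:moments}
\E_b\prod_{i<l}(\mu-i)_+\leq q^{-l}\prod_{i<l}(n-i)\qquad(0\leq l\leq n).
\end{equation}
For $u\geq0$ and real $\mu\in[0,n]$, we have
$$(1+u)^\mu\leq\sum_{l=0}^n\frac{u^l}{l!}\prod_{i<l}(\mu-i)_+.$$
Indeed, the right-hand side is the Taylor polynomial of degree $\lceil\mu\rceil$, and the Lagrange remainder has the sign of $\mu-\lceil\mu\rceil\leq0$. Taking expectations and using (\ref{eq:moments}), we get $\E_b(1+u)^\mu\leq(1+u/q)^n$. With $1+u=\exp(y)$, this yields
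$$\E_b\exp\big(-y\,\nu(S_b)/Q_k\big)\leq\exp(-yn)\Big(1+\frac{\exp(y)-1}q\Big)^n=\exp(-\psi(y)n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
We show by downward induction on $k$ that every multilinear map $S$ on $V_k\times\dots\times V_m$ over $\F$ satisfies
\begin{equation}\label{eq:induction}
\bias(S)\leq q^{m-k}\exp\big(-y_k\nu(S)/Q\big).
\end{equation}
If $k=m$, then $S$ is linear. So $\bias(S)=q^{-\rank S}$, and $\nu(S)\leq(Q_m-1)\rank S$ by the pigeonhole principle. This gives (\ref{eq:induction}).

If $k<m$, then $\bias(S)=\E_b\bias(S_b)$. Apply the induction hypothesis to each $S_b$, and then Lemma \ref{lem:step} with $y=w_ky_{k+1}$. Since $\psi(y)\leq\ln q$, removing the floor costs a factor of at most $q$, and (\ref{eq:induction}) follows.

Now take $k=1$, apply Lemma \ref{lem:nulower}, and let $Q\to\infty$. We obtain
$$\bias(T)\leq q^{m-1}\exp\big(-y_1\grank(T)/\sigma\big)$$
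for every order $d$ tensor $T$. The direct sum of $n$ copies of $T$ has bias $\bias(T)^n$ and geometric rank $n\grank(T)$. Applying the inequality to it, taking $n$th roots and letting $n\to\infty$ removes the factor $q^{m-1}$.
\end{proof}

\end{document}
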